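\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\fm}{\mathfrak m}

\begin{document}

\title[Stability of integrability]{Stability of integrability for commuting vector fields and Dirac structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for families of commuting vector fields, integrability can be an open property. Under two algebraic conditions on the frequencies, which are generic in a wide range of dimensions, every commuting family close to an integrable one is smoothly conjugate to an integrable one. All the Liouville tori persist, including the resonant ones, and so do the elliptic singular orbits. There is no Diophantine condition, and the perturbation need not preserve any function, volume or symplectic form. We obtain open sets of integrable $\bbR^r$-actions on spheres, open sets of integrable foliations, and the stability of action-angle variables under perturbations of a Dirac structure.
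\end{abstract}

\maketitle

\section{Introduction}

By Liouville's theorem, the commuting vector fields of an integrable system can be written near a compact regular level set as
\begin{equation}\label{eqn:Liouville}
X_i=\sum_{j=1}^p\omega_{ij}(z)\frac{\partial}{\partial\theta_j},\qquad \theta\in\bbT^p,\ z\in\bbR^q .
\end{equation}
Zung \cite{Zung-Dirac,Zung-Conceptual} showed that the torus action behind this formula preserves the geometric structures which the system preserves. He deduced the existence of action-angle variables on Dirac manifolds, and listed K.A.M. theory on these manifolds among the problems left open.

Since Poincar\'e, the picture \eqref{eqn:Liouville} has been regarded as fragile. A generic Hamiltonian system is not integrable \cite{MarkusMeyer}. K.A.M. theory recovers only a Cantor family of tori, and to do so it needs external parameters or a preserved structure (see \cite{BroerSevryuk}, and \cite{AlishahLlave} for the presymplectic case). An arbitrary perturbation of one vector field can destroy the resonant tori, and can also make the variables $z$ drift.

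Our aim is to show that both phenomena can disappear when several commuting vector fields are perturbed together. The resonant tori are protected if, for every real $\xi\neq0$, the functions $\sum_j\xi_j\omega_{ij}$, $i=1,\hdots,r$, have no common factor. Drift is excluded if a certain matrix built from the derivatives of $\omega$ is generically injective. Under these two conditions, \emph{every family of $r$ commuting vector fields close to $(X_1,\hdots,X_r)$ has the form \eqref{eqn:Liouville} in suitable smooth coordinates}. Only commutativity is assumed of the perturbation. The first integrals and the torus action are part of the conclusion. The first condition is necessary, and the theorem also holds for torus actions with singular orbits.

For example, when $p\geq q\geq2$, three generic vector fields of the form \eqref{eqn:Liouville} are stable in this sense. On the sphere $S^5$ there is a nonempty $C^\infty$-open set of $\bbR^3$-actions all of which are integrable. On a Dirac manifold the kernel foliation supplies commuting vector fields, and if the kernel is large enough we get a K.A.M. theorem without Cantor sets, in which the Dirac structure itself is perturbed.

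Let us compare with earlier work. The normalization theorems of Ito \cite{Ito} and Zung \cite{Zung-Convergence} need no Diophantine condition, but they assume that a full set of first integrals is given. The stability theorem for fibrations of Langevin and Rosenberg \cite{LangevinRosenberg} requires the first cohomology of the fiber to vanish, which excludes tori. The use of the commutation relation in a Newton scheme is due to Moser \cite{Moser}, and was developed into a method for higher rank actions by Damjanovi\'c and Katok \cite{DK}; see \cite{DFS} for parabolic affine actions. The closest result that we know is that of Chen, Damjanovi\'c and Petkovi\'c \cite{CDP}. They linearize two commuting nearly integrable maps of the cylinder, assuming an intersection property and a semi-conjugacy to a Diophantine rotation.

We follow Moser's method. The new difficulty is that our divisors actually vanish, on resonant sets which are in general dense and may be singular. In each Fourier mode the linearized problem is a complex of matrices of functions, and our conditions say that it is formally exact, in the manner of the criterion of Buchsbaum and Eisenbud \cite{BE}. We turn this into an estimate for smooth functions which is uniform in the mode and stable under perturbation.

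The paper is organized as follows. Section 2 contains this estimate (Proposition \ref{prop:Exact}). In Section 3 we prove the stability theorem (Theorem \ref{thm:Main}), deduce a finite determinacy result (Corollary \ref{cor:Jets}), and discuss the necessity of our conditions (Proposition \ref{prop:Necessary}). In Section 4 we show that the conditions are generic, and apply the theorem to closed manifolds (Theorem \ref{thm:Closed}), to foliations (Corollary \ref{cor:Foliation}), and to Dirac structures (Theorem \ref{thm:Dirac}).

\section{Division of smooth functions}

Smooth means $C^\infty$, and $n\geq2$. We write $\|\cdot\|_K$ for the $C^K$ norm, $|\cdot|_Y$ for the supremum over a set $Y$, and $Y_\tau$ for the $\tau$-neighborhood of $Y$. The constant in $\lesssim$ may depend on $K$ and on the fixed data, but not on the scales $\rho$ and $N$. Exponents denoted by $d$ may increase from line to line, but \emph{never depend on $K$}. Smooth functions in this section are complex valued and compactly supported in $\bbR^n$.

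\begin{lem}[Division by one function]\label{lem:One}
Assume that $\|\Delta\|_{\mu+1}\lesssim1$, and that at each point of $Y$ some derivative of $\Delta$ of order at most $\mu$ has modulus $\gtrsim1$. Then for all small $\rho$, all smooth $\varphi$ and all $K\geq1$,
\[
|\varphi|_Y\lesssim\rho^{-\mu}|\Delta\varphi|_{Y_\rho}+\rho^K\|\varphi\|_K .
\]
\end{lem}

\begin{proof}
Let $x\in Y$. The Taylor polynomial of degree $\mu$ of $w\mapsto\Delta(x+\rho w)$ has norm $\gtrsim\rho^\mu$, and the remainder is $O(\rho^{\mu+1})$. So $|\Delta(x+\rho w)|\gtrsim\rho^\mu$ on some ball of radius $\gtrsim1$ inside the unit ball. On that ball the Taylor polynomial of degree $K-1$ of $\varphi(x+\rho w)$ is bounded by the right hand side. By equivalence of norms on polynomials, so is its value at $0$.
\end{proof}

\begin{defn}
A pair $(\Delta_1,\Delta_2)$ of germs or formal series at $0$ is {\bf $\mu$-coprime} if the $\mu$-jet of $\Delta_1$ is nonzero and the restrictions of $\Delta_1,\Delta_2$ to the $(z_1,z_2)$-plane generate an ideal of codimension at most $\mu$ in $\bbC[[z_1,z_2]]/\fm^{\mu+1}$. Here $\fm$ is the maximal ideal. The pair is {\bf coprime} if this holds for some $\mu$ and some real linear coordinates.
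\end{defn}

Being $\mu$-coprime is an open condition on the $\mu$-jet. By Nakayama's lemma, it implies that the ideal generated in $\bbC[[z_1,z_2]]$ contains $\fm^\mu$. Thus a pair is coprime exactly when $\Delta_1$ has a nonzero Taylor series and this ideal has finite codimension for some plane. In particular $(\Delta_1^2,\Delta_2^2)$ is then coprime too.

\begin{lem}\label{lem:Coprime}
Series $g_1,\hdots,g_r\in\bbR[[z_1,\hdots,z_n]]$ have no common non-invertible divisor if and only if two of their real linear combinations form a coprime pair.
\end{lem}

\begin{proof}
A common divisor makes the codimension infinite on every plane. Conversely, assume that there is none. If some $g_i$ is invertible, take $(g_i,g_i)$. Otherwise let $\Delta_1$ be a nonzero $g_i$. The combinations divisible by a given prime factor of $\Delta_1$ form a proper subspace. Choose $\Delta_2$ outside these finitely many subspaces. Then $\bbR[[z]]/(\Delta_1,\Delta_2)$ has Krull dimension $n-2$. Choosing $n-2$ linear forms successively outside the minimal primes, we cut it down to dimension $0$.
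\end{proof}

The next lemma is a quantitative form of the statement that if $G_1$ divides $G_2F_1$ and is prime to $G_2$, then it divides $F_1$.

\begin{lem}[Division by two functions]\label{lem:Two}
Every $\mu$-coprime $\mu$-jet has a neighborhood $\cJ$ with the following property. Let $\rho$ be small, and let $G_1,G_2,F_1,F_2$ be holomorphic on $\{|z|<\rho\}\subset\bbC^n$. Assume that the $\mu$-jet of $(G_1,G_2)$ at $0$ is in $\cJ$, and that the derivatives of order $\mu+1$ of $G_1,G_2$ are $\lesssim1$. Then there is a holomorphic function $U$ on $\{|z|<c\rho\}$ such that
\[
|U|\leq\rho^{-d}\sup|F_1|,\qquad |F_1-G_1U|\leq\rho^{-d}\sup|G_1F_2-G_2F_1| .
\]
Here $c,d>0$ depend only on $\cJ$ and on the bound for the derivatives.
\end{lem}

\begin{proof}
Put $h=G_1F_2-G_2F_1$. Let $e_1,\hdots,e_n$ be the standard basis. By openness, we can choose a bounded $\cJ$, a small ball $\cO\subset\bbC^n$ around $e_1$, and a space $E$ of polynomials in two variables with $\dim E\leq\mu$, such that the following holds for all $e\in\cO$. On the plane with basis $(e,e_2)$, every polynomial $\varphi$ of degree at most $\mu$ can be written as
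\begin{equation}\label{eqn:Jet}
\varphi=\varphi_0+a_1G_1+a_2G_2+O(\|\varphi\|\,|z|^{\mu+1}),
\end{equation}
where $\varphi_0\in E$ and $a_1,a_2$ are polynomials of norm $\lesssim\|\varphi\|$.

\emph{Step 1: Weierstrass division at scale $\rho$.} Let $\Pi(w)$ be the Taylor polynomial of degree $\mu$ of $G_1(\rho w/10)$, and let $b$ be its norm. Then $b\gtrsim\rho^\mu$, and the remainder is $O(\rho b)$. By equivalence of norms there is $e\in\cO$ with $|\Pi(e)|\gtrsim b$. We use the coordinates $(s,t)\in\bbC\times\bbC^{n-1}$ given by
\[
z=\tfrac{\rho}{10}\bigl(se+(0,t)\bigr),\qquad |s|\leq4,\ |t|\leq1 .
\]
Choose $a\in[2,3]$ such that the circle $|s|=a$ is at distance at least $1/(2\mu+2)$ from the roots of $s\mapsto\Pi(se)$. Factoring this polynomial, we get $|\Pi(se)|\gtrsim|\Pi(e)|$ on the circle. So there is a constant $\kappa>0$ such that $|G_1|\gtrsim b$ when $||s|-a|\leq\kappa$ and $|t|\leq\kappa$.

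By Rouch\'e's theorem, for $|t|\leq\kappa$ the function $G_1(\cdot,t)$ has a constant number $\nu\leq\mu$ of zeros $s_j(t)$ in $|s|<a$. The function $W=\prod_j(s-s_j(t))$ is holomorphic, and $|W|$ is comparable to $1$ on the circle. The function $V=G_1/W$ has no zeros in the disk, so $|V|\gtrsim b$ there. For a holomorphic $F$, write
\[
F=W\,\widetilde F+[F],\qquad \widetilde F(s,t)=\frac1{2\pi\sqrt{-1}}\oint_{|\sigma|=a}\frac{F(\sigma,t)\,d\sigma}{W(\sigma,t)(\sigma-s)} .
\]
Then $[F]$ is a polynomial in $s$ of degree less than $\nu$. Its coefficients are holomorphic in $t$ and $\lesssim\sup|F|$, and $|\widetilde F|\lesssim\sup|F|$ for $|s|\leq1$. Put $U=\widetilde F_1/V$. The first inequality holds, and $F_1-G_1U=[F_1]$.

Let $T(t)$ be the matrix of $F\mapsto[G_2F]$ on polynomials of degree less than $\nu$. It is bounded, and $R(t)=\det T(t)=\prod_jG_2(s_j(t),t)$. Since $T[F_1]=-[h]$, every coefficient $\psi(t)$ of $[F_1]$ satisfies
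\begin{equation}\label{eqn:Resultant}
|R\psi|\lesssim\sup|h| .
\end{equation}

\emph{Step 2: a lower bound for $R$.} The following interpolation argument is in the spirit of \cite{BN}. Take $\mu+1$ equally spaced points $t^0,\hdots,t^\mu$ on the segment from $0$ to $(\kappa/10,0,\hdots,0)$. Let $c'>0$ be a small constant. Suppose that for every $i$ there is a zero of $G_1(\cdot,t^i)$ in the disk at which $|G_2|<c'\rho^\mu$. We get $\mu+1$ points in the plane spanned by $e,e_2$, whose second coordinates are at mutual distances $\gtrsim\rho$.

Every unit vector $y\in\bbC^{\mu+1}$ is the vector of values at these points of a polynomial of degree at most $\mu$ and norm $\lesssim\rho^{-\mu}$. By \eqref{eqn:Jet}, $y$ is within $O(c'+\rho)$ of the space of value vectors of elements of $E$. This space has dimension at most $\mu$, so we get a contradiction by taking $y$ orthogonal to it. Hence $|R(t^*)|\gtrsim\rho^{\mu^2}$ for some $t^*$ with $|t^*|\leq\kappa/10$.

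\emph{Step 3: division by $R$.} Let $C$ be a constant with $|R|\leq C$, and let $|t|\leq\kappa/10$. The function $\log(|R|/C)$ is subharmonic and nonpositive, and $B(t,\kappa/5)\subset B(t^*,\kappa/2)$. So its mean over the first ball is at least $(5/2)^{2n-2}\log(|R(t^*)|/C)$. The sub-mean inequality for $\log|\psi|$ on that ball, together with \eqref{eqn:Resultant}, gives $|\psi(t)|\leq\rho^{-d}\sup|h|$.
\end{proof}

\begin{defn}
A {\bf complex} is a tuple $\cC=(A,B,P_1,P_2,\Delta_1,\Delta_2)$ of four smooth matrix functions and two smooth scalar functions such that, on a fixed ball around $0$,
\[
BA=0,\qquad P_1A=\Delta_1\,\mathrm{Id},\qquad P_2A=\Delta_2\,\mathrm{Id}.
\]
It is {\bf regular} at $0$ if $(\Delta_1,\Delta_2)$ is coprime and the map $w\mapsto(Bw,P_1w)$ is injective over the field of fractions of the formal series at $0$.
\end{defn}

\begin{prop}[Approximate exactness]\label{prop:Exact}
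Let $\cC^0$ be regular at $0$. Then there are $\mu,d,\delta>0$ and a ball $\mathcal V$ around $0$ with the following property. Let $\cC$ be a complex with $\|\cC-\cC^0\|_{\mu+1}\leq\delta$, let $Y\subset\mathcal V$, let $N$ be large, and put $\tau=N^{-1/2}$. For every smooth $f$ with $\|f\|_0\leq1$ there is a smooth $u$ such that, for all $K$,
\begin{gather*}
\|u\|_K\lesssim N^{K+d}\|f\|_0,\\
|f-Au|_Y\lesssim N^d\bigl(|Bf|_{Y_\tau}+N^{-K}(\|f\|_K+\|\cC\|_K)+N^{-K/2}\bigr).
\end{gather*}
\end{prop}

\begin{proof}
Call a quantity \emph{small} if it satisfies the last bound for all $K$. Let $\Delta_0$ be a maximal minor of $w\mapsto(Bw,P_1w)$ whose Taylor series is nonzero for $\cC^0$. Choose $\mu,\delta,\mathcal V$ so that, on a neighborhood of $\overline{\mathcal V}$, Lemma \ref{lem:One} applies to $\Delta_0$ and $\Delta_1$, and the $\mu$-jets of $(\Delta_1,\Delta_2)$ lie well inside the set $\cJ$ of Lemma \ref{lem:Two}.

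Put $w=\Delta_1f-AP_1f$. Then $Bw=\Delta_1Bf$ and $P_1w=0$, so $|\Delta_0w|\lesssim|Bf|$ by Cramer's rule. By Lemma \ref{lem:One} with $\rho=1/N$, $w$ is small on $Y_{3\tau/4}$. Hence so is
\[
P_2w=\Delta_1P_2f-\Delta_2P_1f .
\]

Let $\Phi$ be a function whose Fourier transform is smooth, supported in the ball of radius $2$, and equal to $1$ on the unit ball. It is entire, and decreases rapidly in every strip around $\bbR^n$. Let $S_N$ be the convolution with $N^n\Phi(N\cdot)$. Then $\|\varphi-S_N\varphi\|_j\lesssim N^{j-K}\|\varphi\|_K$ for $j\leq K$, and the derivatives of order $j$ of $S_N\varphi$ are $\lesssim\|\varphi\|_j$ on $|\mathrm{Im}\,z|\leq1/N$.

Put $G_j=S_N\Delta_j$, $F_j=S_N(P_jf)$ and $h=G_1F_2-G_2F_1$. Then $h$ is bounded on $\bbR^n$ and small on $Y_{3\tau/4}$. Its spectrum lies in the ball of radius $4N$, so $h=S_{4N}h$. By the decay of $\Phi$, for $x\in Y_{\tau/2}$ and complex $z$ with $|z-x|<1/N$,
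\[
|h(z)|\lesssim|h|_{Y_{3\tau/4}}+(N\tau)^{-K},
\]
which is small. Apply Lemma \ref{lem:Two} with $\rho=1/N$ at those points $x_\alpha$ of a fine enough grid of mesh comparable to $1/N$ which lie in $Y_{\tau/2}$. We get functions $U_\alpha$. Put $u=\sum\chi_\alpha U_\alpha$, where the $\chi_\alpha$ form a partition of unity on $Y_{\tau/4}$, are supported in $B(x_\alpha,c/2N)$, and satisfy $\|\chi_\alpha\|_K\lesssim N^K$. Cauchy's inequalities give the bound on $\|u\|_K$, and $P_1f-\Delta_1u$ is small on $Y_{\tau/4}$.

Therefore $\Delta_1(f-Au)=w+A(P_1f-\Delta_1u)$ is small on $Y_{\tau/4}$. Also $\|f-Au\|_K\lesssim N^d(\|f\|_K+\|\cC\|_K+N^K)$. Lemma \ref{lem:One} with $\rho=N^{-2}$ now shows that $f-Au$ is small on $Y$.
\end{proof}

\section{Stability of Liouville torus actions}

Let $\bbT^p=\bbR^p/\bbZ^p$ act smoothly and effectively on a connected manifold $M$ of dimension $n=p+q$. Denote by $\zeta^\sharp$ the vector field generated by $\zeta\in\bbR^p$. We use the same notation when $\zeta$ is a function $M\to\bbR^p$.

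\begin{defn}
A {\bf Liouville family} is a tuple $(\omega_1^\sharp,\hdots,\omega_r^\sharp)$, where the {\bf frequency maps} $\omega_i:M\to\bbR^p$ are smooth and $\bbT^p$-invariant. It is {\bf nondegenerate} at $x\in M$ if the following resonance and drift conditions hold.

{\rm(R)} For every $\xi\in\bbR^p\setminus\{0\}$, the Taylor series at $x$ of $\langle\xi,\omega_1\rangle,\hdots,\langle\xi,\omega_r\rangle$ have no common non-invertible divisor.

{\rm(D)} Some minor of order $rq$ of the bundle map
\begin{equation}\label{eqn:Drift}
(TM)^r\ni(v_1,\hdots,v_r)\longmapsto\Bigl(\bigl(d\omega_j(v_i)-d\omega_i(v_j)\bigr)^\sharp\Bigr)_{i<j}
\end{equation}
has a nonzero Taylor series at $x$.
\end{defn}

The vector fields of a Liouville family commute, and all invariant functions are first integrals. Where the action is free, the family has the form \eqref{eqn:Liouville}. The map \eqref{eqn:Drift} kills the vectors tangent to the orbits, so $rq$ is its largest possible generic rank. By Lemma \ref{lem:Coprime} and the compactness of the sphere $|\xi|=1$, nondegeneracy on a compact set is an open condition.

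\begin{thm}[Stability of integrability]\label{thm:Main}
Let $X^0=(\omega^0)^\sharp$ be a Liouville family which is nondegenerate at every point of a compact invariant set $Q$. Let $\cU$ be a neighborhood of $Q$, and let $\ell\geq1$ and $\eta>0$. Then there are $K$, $\delta>0$ and an invariant neighborhood $\cU'$ of $Q$ with the following property.

If $X_1,\hdots,X_r$ are smooth commuting vector fields on $\cU$ with $\|X-X^0\|_K\leq\delta$, then there are a smooth embedding $\Psi:\cU'\to\cU$ and smooth invariant maps $\omega_i$ such that
\[
\Psi^*X_i=\omega_i^\sharp\qquad(i=1,\hdots,r).
\]
Moreover $\Psi$ and $\omega$ are $\eta$-close in $C^\ell$ to the identity and to $\omega^0$. If $Q=M$, then $\Psi$ is a diffeomorphism of $M$.
\end{thm}

\begin{proof}
Fix an invariant metric, so that the neighborhoods $Q_s$ are invariant. After multiplying $\omega^0$ by an invariant cutoff, all our objects are supported in a fixed compact set. Norms are computed in a finite atlas, scaled so that Riemannian distances do not exceed Euclidean ones. We use the standard interpolation and tame inequalities \cite{Hamilton}. In particular, if $\Psi$ is the time-one map of a vector field $u$ with $\|u\|_2\lesssim1$, then
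\begin{equation}\label{eqn:Tame}
\|\Psi^*X\|_K\lesssim\|X\|_K+\|X\|_0\|u\|_{K+1}.
\end{equation}

We first prove that there are $s_*,\delta_*,\mu,d>0$ for which the following holds.

\smallskip
\noindent\emph{Inductive step. Let $N$ be large, $\tau=N^{-1/2}$ and $2\tau<s\leq s_*$. Let $X_i=\omega_i^\sharp+f_i$ commute on $Q_s$, where $\omega$ is invariant, $\|\omega-\omega^0\|_\mu\leq\delta_*$ and $\varepsilon:=\|f\|_0\leq N^{-d}$. Put $L_K=\|f\|_K+\|\omega\|_K$. Then there are a vector field $u$, with time-one map $\Psi$, an invariant $\omega^+$, and $f^+$, such that $\Psi(Q_{s-2\tau})\subset Q_s$, $\Psi^*X_i=(\omega_i^+)^\sharp+f_i^+$ on $Q_{s-2\tau}$, and for all $K$}
\begin{gather}
\|u\|_K+\|\omega^+-\omega\|_K\lesssim N^{K+d-2}\varepsilon,\label{eqn:S1}\\
\|f^+\|_0\lesssim N^d\bigl(\varepsilon^2+N^{-K}L_K+N^{-K/2}\bigr),\label{eqn:S2}\\
\|f^+\|_K+\|\omega^+\|_K\lesssim L_K+N^K.\label{eqn:S3}
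\end{gather}

Call a quantity \emph{negligible} if it satisfies a bound of the form \eqref{eqn:S2} for all $K$. The value of $d$ is fixed at the end.

\emph{1) Fourier modes.} Write $f_i=\sum_{k\in\bbZ^p}f_{i,k}$, where $f_{i,k}$ is the component of weight $k$ for the torus action. Then $\|f_{i,k}\|_K\lesssim\|f\|_K$. Also $\|f_{i,k}\|_0\lesssim|k|^{-K}\|f\|_K$ for $k\neq0$, so the sum of the terms with $|k|>N$ is negligible.

Put $\cN_iv=(d\omega_i(v))^\sharp$. Since $\omega$ is invariant, $\cN_i\cN_j=0$ for all $i,j$. If $v$ is a complex vector field of weight $k$, then
\[
[\omega_i^\sharp,v]=T_iv,\qquad T_i=2\pi\sqrt{-1}\,\langle k,\omega_i\rangle-\cN_i .
\]
The $T_i$ are equivariant bundle maps which commute with each other. On $Q_s$, the component of weight $k$ of the relation $[X_i,X_j]=0$ reads
\begin{equation}\label{eqn:Cocycle}
T_if_{j,k}-T_jf_{i,k}=-[f_i,f_j]_k .
\end{equation}
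The right hand side is $\lesssim\varepsilon\|f\|_1$. This is negligible, because $\|f\|_1\lesssim N\varepsilon+N^{1-K}L_K$ by interpolation.

\emph{2) The modes $0<|k|\leq N$.} We have $T_i/|k|=g_i-\lambda\cN_i$, where $g_i=2\pi\sqrt{-1}\langle\xi,\omega_i\rangle$, $\xi=k/|k|$ and $\lambda=1/|k|$. Let $(\xi,\lambda)$ range over the compact set $S^{p-1}\times[0,1]$, and put
\[
Av=\bigl((g_i-\lambda\cN_i)v\bigr)_i,\qquad Bw=\bigl((g_i-\lambda\cN_i)w_j-(g_j-\lambda\cN_j)w_i\bigr)_{i<j}.
\]
For $c\in\bbR^r$ write $g_c=\sum c_ig_i$, and define $\cN_c$ and $w_c$ similarly. Fix $x\in Q$ and $(\xi,\lambda)$. By (R) and Lemma \ref{lem:Coprime} there are $c,c'$ such that, for $\omega=\omega^0$, the pair $(g_c,g_{c'})$ is coprime at $x$. Put
\[
P_1w=(g_c+\lambda\cN_c)w_c,\quad P_2w=(g_{c'}+\lambda\cN_{c'})w_{c'},\quad\Delta_1=g_c^2,\quad\Delta_2=g_{c'}^2 .
\]
This is a complex, and for $\omega=\omega^0$ it is regular at $x$. Indeed, $g_c\pm\lambda\cN_c$ are invertible over the field of fractions. So $P_1w=0$ gives $w_c=0$, and then $Bw=0$ gives $(g_c-\lambda\cN_c)w_j=0$ for all $j$.

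Proposition \ref{prop:Exact} therefore applies near $x$, for all nearby $(\xi,\lambda)$ and all $\omega$ close to $\omega^0$ in some $C^\mu$. Finitely many such product neighborhoods cover $\overline{Q_{s_*}}\times S^{p-1}\times[0,1]$ if $s_*$ is small. So all the constants are uniform in $k$. Note that $\|\cC\|_{K-1}\lesssim1+L_K$.

Apply the proposition to $(f_{i,k})_i$, using \eqref{eqn:Cocycle}. Patch the local solutions with a partition of unity, take the component of weight $k$, and divide by $|k|$. Since $A$ is an equivariant bundle map, we get a vector field $u_k$ of weight $k$ such that $f_{i,k}-[\omega_i^\sharp,u_k]$ is negligible on $Q_{s-\tau}$. Let $u$ be the real part of $\sum_{0<|k|\leq N}u_k$. It satisfies \eqref{eqn:S1}, and
\begin{equation}\label{eqn:Osc}
f_i-f_{i,0}-[\omega_i^\sharp,u]\quad\text{is negligible on }Q_{s-\tau}.
\end{equation}

\emph{3) The mode $k=0$.} Now let $B$ be the map \eqref{eqn:Drift}, and let $A(\zeta_1,\hdots,\zeta_r)=(\zeta_1^\sharp,\hdots,\zeta_r^\sharp)$. Then $BA=0$.

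We claim that at every point $x$ two maximal minors of $\zeta\mapsto\zeta^\sharp$ are coprime. Let $H$ be the identity component of the stabilizer of $x$, let $h=\dim H$, and choose a complementary subtorus. By the slice theorem there are local coordinates in which this subtorus acts by translations of the first $p-h$ coordinates, and $H$ acts linearly and effectively on the others. Choose $h$ independent weights of $H$, with complex coordinates $x_j+\sqrt{-1}y_j$. Up to nonzero constants, $\Delta_1=x_1\cdots x_h$ and $\Delta_2=y_1\cdots y_h$ are maximal minors, and they are coprime.

Cramer's rule gives $P_1,P_2$ with $P_jA=\Delta_j\mathrm{Id}$. For $\omega=\omega^0$ and $x\in Q$, the rank of $A$ over the field of fractions is $rp$, and by (D) that of $B$ is at least $rq$. Hence $\ker B=\mathrm{im}\,A$. As $P_1$ is injective on $\mathrm{im}\,A$, the complex is regular.

Apply Proposition \ref{prop:Exact} to $(f_{i,0})_i$, using \eqref{eqn:Cocycle} with $k=0$. After patching and averaging, we get invariant maps $\zeta_i$ such that $\omega^+=\omega+\zeta$ satisfies \eqref{eqn:S1} and
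\begin{equation}\label{eqn:Mean}
f_{i,0}-\zeta_i^\sharp\quad\text{is negligible on }Q_{s-\tau}.
\end{equation}

\emph{4) Conjugation.} By \eqref{eqn:S1} and $\varepsilon\leq N^{-d}$ we have $\|u\|_K\lesssim N^{K-2}$. In particular $\Psi$ moves points by less than $\tau$. Taylor's formula along the flow of $u$ gives
\[
\Psi^*X_i=\omega_i^\sharp+f_i-[\omega_i^\sharp,u]+O(\|u\|_2^2+\|u\|_1\|f\|_1).
\]
By \eqref{eqn:Osc} and \eqref{eqn:Mean}, $\Psi^*X_i-(\omega_i^+)^\sharp$ is negligible on $Q_{s-\tau}$. Let $f_i^+$ be its product with a cutoff $\chi$ which equals $1$ on $Q_{s-2\tau}$, is supported in $Q_{s-\tau}$, and satisfies $\|\chi\|_K\lesssim\tau^{-K}$. Then \eqref{eqn:S2} holds, and \eqref{eqn:S3} follows from \eqref{eqn:Tame}. The inductive step is proved.

\emph{5) Iteration.} Put $a=4d+\ell+\mu+2$ and fix $K>4d+8a$. Fix $s_0\leq s_*$ with $Q_{2s_0}\subset\cU$. Put $N_{j+1}=N_j^{3/2}$ and $s_{j+1}=s_j-2N_j^{-1/2}$, with $N_0$ so large that $s_j\geq s_0/2$ for all $j$. We start with $\omega^0$ and with $f^0=X-X^0$, cut off outside $Q_{s_0}$. We apply the inductive step with $N=N_0,N_1,\hdots$, obtaining $u^j,\Psi_j,\omega^j,f^j$, and we claim that
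\begin{equation}\label{eqn:Induction}
\varepsilon_j=\|f^j\|_0\leq N_j^{-a},\qquad L_K^j=\|f^j\|_K+\|\omega^j\|_K\leq N_j^{3K/4}.
\end{equation}
This holds for $j=0$ if $N_0$ is large and $\delta$ is then chosen small. If it holds up to $j$, then $\|\omega^j-\omega^0\|_\mu\leq\delta_*$ by \eqref{eqn:S1}, so the step applies. It gives
\[
\varepsilon_{j+1}\lesssim N_j^{d-2a}+N_j^{d-K/4},\qquad L_K^{j+1}\lesssim N_j^K=N_{j+1}^{2K/3}.
\]
These imply \eqref{eqn:Induction} for $j+1$, provided $N_0$ is large.

Now let $K'\geq1$ be arbitrary. By \eqref{eqn:S3}, the same induction, started from a large $j$, gives $L_{K'}^j=O(N_j^{3K'/4})$. Then \eqref{eqn:S2} gives
\[
\varepsilon_{j+1}=O\bigl(N_j^d\varepsilon_j^2+N_j^{d-K'/4}\bigr).
\]
So $\varepsilon_j=O(N_j^{-b})$ with $b\geq4d$ implies $\varepsilon_j=O(N_j^{-7b/6})$. Hence $\varepsilon_j$ decreases faster than every power of $N_j$. By \eqref{eqn:S1}, the series $\sum u^j$ and $\sum(\omega^{j+1}-\omega^j)$ converge absolutely in every $C^{K'}$. Thus $\Psi_0\circ\cdots\circ\Psi_j$ and $\omega^j$ converge in $C^\infty$ to limits $\Psi$ and $\omega$, and $\Psi^*X_i=\omega_i^\sharp$ on $\cU'=Q_{s_0/2}$. By \eqref{eqn:S1} and \eqref{eqn:Induction}, $\Psi$ and $\omega$ are as close in $C^\ell$ to the identity and to $\omega^0$ as we wish, if $N_0$ is large.
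\end{proof}

The same proof shows that integrability near $Q$ can be read from a finite jet, with no smallness assumption. For instance, $Q$ may be a single torus, resonant or not, or a fixed point.

\begin{cor}[Finite determinacy]\label{cor:Jets}
Let $X^0$ and $Q$ be as in Theorem \ref{thm:Main}. There is an integer $\nu$ such that every smooth commuting family $X$ with the same $\nu$-jet as $X^0$ at the points of $Q$ is smoothly conjugate, near $Q$, to a Liouville family.
\end{cor}

\begin{proof}
In part 5) of the proof take $\nu\geq2a$ and $s_0=5N_0^{-1/2}$, and cut off $X-X^0$ between $Q_{s_0}$ and $Q_{2s_0}$. Then $\varepsilon_0=O(N_0^{-a-1/2})$ and $L_K^0=O(N_0^{K/2})$. So \eqref{eqn:Induction} holds for $j=0$ when $N_0$ is large. The resulting $\Psi$ moves points by $O(N_0^{-2})$, so $\Psi(Q_{s_0/2})$ contains $Q$.
\end{proof}

All trajectories of a Liouville family are recurrent. The next result therefore shows that neither condition can be dropped.

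\begin{prop}[Necessity of the conditions]\label{prop:Necessary}
Consider a family \eqref{eqn:Liouville}. Assume either that {\rm(R)} fails on the torus $z=0$, or that the $\omega_i$ are affine in $z$ and {\rm(D)} fails. Then there are commuting families, arbitrarily $C^\infty$-close to it, with a non-recurrent trajectory through this torus.
\end{prop}

\begin{proof}
In the second case there are constant vectors $v_i\in\bbR^q$, not all zero, with $d\omega_j(v_i)=d\omega_i(v_j)$. The fields $X_i+\epsilon\,v_i\cdot\partial/\partial z$ have the required properties.

In the first case, Borel's lemma gives $\xi\neq0$ and smooth functions $\varphi(z),a_i(z)$ such that $\varphi(0)=0$ and $\langle\xi,\omega_i\rangle-\varphi a_i$ is flat at $0$. By a small change of $\omega$ we can make this difference vanish near $0$, and also arrange that $a_1(0)\neq0$. Composing $\omega$ with a linear map close to the identity and rescaling $\varphi$, we can assume that $\xi\in\bbZ^p$. Choose $\zeta$ with $\langle\xi,\zeta\rangle=1$ and a cutoff $\chi(z)$ with small support and $\chi(0)=1$. Put
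\[
X_i'=X_i+\epsilon\,a_iY,\qquad Y=\chi(z)\sin(2\pi\langle\xi,\theta\rangle)\,\zeta^\sharp .
\]
The bracket $[X_i,a_jY]$ is symmetric in $i,j$, and $[a_iY,a_jY]=0$. So the $X_i'$ commute. On the torus $z=0$, the angle $\psi=\langle\xi,\theta\rangle$ satisfies $\dot\psi=\epsilon a_1(0)\sin2\pi\psi$ along $X_1'$.
\end{proof}

\section{Stability of action-angle variables}

\subsection{Generic frequency maps}

Let $\Omega\subset\bbR^q$ be a compact convex body, with $q\geq2$. We consider frequency maps $\omega_i:\Omega\to\bbR^p$ and the following condition, which implies (R).

\smallskip
(R$'$) For all $z\in\Omega$ and $\xi\neq0$, the restrictions of $\langle\xi,\omega_1-\omega_1(z)\rangle$ and $\langle\xi,\omega_2-\omega_2(z)\rangle$ to the $(z_1,z_2)$-plane through $z$ generate an ideal of finite codimension in the formal series at $z$.
\smallskip

With $\Lambda_i=d\omega_i$, condition (D) says that some maximal minor of the linear system
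\begin{equation}\label{eqn:Linear}
\Lambda_iv_j=\Lambda_jv_i\quad(i<j),\qquad v_i\in\bbR^q,
\end{equation}
has a nonzero Taylor series.

\begin{prop}[Genericity]\label{prop:Generic}
In each of the following spaces, the set where {\rm(R$'$)} and {\rm(D)} hold on $\Omega$ is $C^\infty$-open and contains a dense set of polynomial maps: \\
i) all $(\omega_1,\hdots,\omega_r)$, if $r=2$ and $p\geq2q$, or if $r\geq3$ and $p\geq q$; \\
ii) all partial gradients $\omega_i=\nabla_xh_i(x,c)$, where $z=(x,c)\in\bbR^p\times\bbR^s$, if $p\geq2$ and $r\geq2s+4$.
\end{prop}

\begin{proof}
Openness follows from compactness, since at each point the conditions are ensured by an open condition on a finite jet.

For (R$'$) we use the classical fact that germs of infinite multiplicity have infinite codimension \cite{Tougeron}. Let us recall why. Let $\Sigma_\mu$ be the algebraic set of $\mu$-jets of maps $\bbC^2\to\bbC^2$ at $0$ whose ideal has codimension greater than $\mu$ modulo $\fm^{\mu+1}$. For $\mu'=(\mu+1)^2$, the set $\Sigma_{\mu'}$ projects into $\Sigma_\mu$. It contains no whole fiber of the projection, because adding $(z_1^{\mu+1},z_2^{\mu+1})$ to a $\mu$-jet gives multiplicity at most $\mu'$, by B\'ezout's theorem. So $\Sigma_{\mu'}$ has larger codimension than $\Sigma_\mu$.

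Fix $\mu$ such that this codimension exceeds $p+q+1$. Add to each $\omega_i$ a variable polynomial of degree at most $\mu$, or to each $h_i$ one of degree at most $\mu+1$. For fixed $(z,\xi,y)\in\Omega\times S^{p-1}\times\bbR^2$, the planar $\mu$-jet at $z$ of $(\langle\xi,\omega_i\rangle-y_i)_{i=1,2}$ is an affine surjective function of the added coefficients. By counting dimensions, for almost all coefficients this jet avoids $\Sigma_\mu$ for all $(z,\xi,y)$. This gives (R$'$).

A nonzero polynomial has a nonzero Taylor series at every point. So for (D) it suffices to find, in each case, constant matrices $\Lambda_i$ of the allowed form for which \eqref{eqn:Linear} has only the zero solution.

In case i) with $r=2$, take two injections with independent images. For $r\geq3$ we may assume $p=q$. Take $\Lambda_1=\mathrm{Id}$, and $\Lambda_2,\Lambda_3$ with an invertible commutator. Then $v_j=\Lambda_jv_1$ and $[\Lambda_2,\Lambda_3]v_1=0$.

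In case ii) the only constraint is that the $x$-block of $\Lambda_i$ be symmetric. For $i\leq4$ take $\Lambda_i(x,c)=S_ix$, where $S_1=\mathrm{Id}$, $S_2=\mathrm{diag}(1,\hdots,p)$, and $[S_2,S_3]$ and $[S_2,S_4]$ have no common kernel. This is possible because $[S_2,S]$, with $S$ symmetric, can be any antisymmetric matrix. Take $2s$ further maps $\Lambda_{\alpha\beta}(x,c)=c_\beta e_\alpha$, for $\alpha=1,2$ and $\beta\leq s$, and let any remaining maps be zero. Write $v_i=(x^i,c^i)$.

The equations with $i,j\leq4$ give $x^1=0$. The equations which pair $1$ and $2$ with $\alpha\beta$ give $\alpha c^1_\beta=c^2_\beta$ for $\alpha=1,2$. So $v_1=0$, and hence $x^j=0$ for all $j$. Finally, for any $j$ and $\beta$, choose $\alpha$ such that $e_\alpha$ is not in the image of the $c$-block of $\Lambda_j$. Then $c^j_\beta e_\alpha=\Lambda_jv_{\alpha\beta}$ gives $c^j_\beta=0$.
\end{proof}

\subsection{Closed manifolds and foliations}

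\begin{thm}[Open sets of integrable actions]\label{thm:Closed}
Consider one of the following families: \\
i) $M=S^{2p-1}\subset\bbC^p$ with the standard torus action, $p\geq3$, $r\geq3$, and $X_i^0=(\omega_i\circ J)^\sharp$, where $J=(|w_1|^2,\hdots,|w_{p-1}|^2)$; \\
ii) $M$ is a compact symplectic toric manifold of dimension at least $4$ with momentum map $J$, $r\geq4$, and $X_i^0$ is the Hamiltonian vector field of $h_i\circ J$. \\
For an open dense set of $\omega$, respectively $h$, every $r$-tuple of commuting vector fields on $M$ which is $C^\infty$-close to $X^0$ is conjugate to a Liouville family by a diffeomorphism of $M$.
\end{thm}

In case ii) the perturbed vector fields are not assumed to be Hamiltonian.

\begin{proof}
By Theorem \ref{thm:Main} and openness, it is enough to check nondegeneracy on $M$ for the polynomial maps of Proposition \ref{prop:Generic}, with $\Omega=J(M)$.

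The action and $J$ are analytic in the standard local models, and \eqref{eqn:Drift} has rank $rq$ on a dense set. This gives (D) at every point.

Through each point there passes a $q$-dimensional submanifold on which $J=(y_1^2,\hdots,y_h^2,y_{h+1},\hdots,y_q)$, in suitable affine coordinates $z$ on $\Omega$. The ring $\bbR[[y]]$ is finite over $\bbR[[z]]$. So, by (R) on $\Omega$, its quotient by the series $\langle\xi,\omega_i\circ J\rangle$ is zero or has dimension at most $q-2$. A common non-invertible divisor on $M$ would force this dimension to be at least $q-1$. This gives (R).
\end{proof}

\begin{cor}[Open sets of integrable foliations]\label{cor:Foliation}
Let $\omega$ satisfy {\rm(R$'$)} and {\rm(D)}, and let $\mathcal F$ be the foliation of $\bbT^r\times\bbT^p\times\Omega$ spanned by the vector fields $\partial/\partial\vartheta_i+\omega_i(z)\cdot\partial/\partial\theta$. Over any compact subset of the interior of $\Omega$, every foliation $C^\infty$-close to $\mathcal F$ is smoothly conjugate to one which is tangent to the tori $z=const$ and linear on each of them.
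\end{cor}

\begin{proof}
A nearby foliation has a unique frame $X_i$ with $d\vartheta_j(X_i)=\delta_{ij}$, and this frame commutes. The frequency maps $(e_i,\omega_i)$ satisfy (D). They also satisfy (R): if the $\theta$-component of $\xi$ is nonzero use (R$'$), and otherwise one of the $r$ functions is a nonzero constant. Now apply Theorem \ref{thm:Main}.
\end{proof}

\subsection{Dirac structures}

We use the terminology of \cite{Zung-Dirac}. A Dirac structure $\cD\subset TM\oplus T^*M$ is regular of bi-corank $(r_0,s)$ if its kernel $\cD\cap TM$ has constant rank $r_0$ and its presymplectic leaves have constant codimension $s$. Then $\dim M=2m+r_0+s$. A function $H$ is Hamiltonian if $(X,dH)\in\Gamma(\cD)$ for some $X$.

The theorem on full action-angle variables of \cite{Zung-Dirac} concerns an integrable system with $m+r_0$ Hamiltonian vector fields on such a manifold. It says that near a Liouville torus there are coordinates
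\[
(\theta,\vartheta,x,c)\in\bbT^m\times\bbT^{r_0}\times\Omega,\qquad \Omega\subset\bbR^m\times\bbR^s,
\]
in which the leaves are given by $c=const$, and their presymplectic forms by
\begin{equation}\label{eqn:AA}
\sum_{i=1}^m dx_i\wedge d\theta_i+\sum_{j=1}^{r_0}d\varphi_j(x,c)\wedge d\vartheta_j .
\end{equation}
Denote this Dirac structure by $\cD_\varphi$. Let $h_1,\hdots,h_l$ be functions of $z=(x,c)$. The case $l=0$ is allowed.

We need the following case of Zung's structure-preserving property \cite{Zung-Conceptual}. We include a short proof.

\begin{lem}\label{lem:Preserve}
Consider a family \eqref{eqn:Liouville} such that, for every $k\in\bbZ^p\setminus\{0\}$, the functions $\langle k,\omega_i\rangle$ do not all vanish on an open set. Then every function and every subbundle $\cD\subset TM\oplus T^*M$ preserved by the $X_i$ is preserved by the torus action.
\end{lem}

\begin{proof}
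By Baire's theorem, for a dense set of $z$ some constant combination $X$ of the $X_i$ has dense orbits on the torus over $z$. By continuity it suffices to work on such a torus, where the claim for functions is clear.

In the coordinate frame, the flow of $X$ acts on the fibers over this torus by $e^{t\cN}$, with $\cN$ nilpotent and constant. So the fiber of $\cD$ along a trajectory is a polynomial curve in Pl\"ucker coordinates. As $t\to\infty$, it converges to a fixed point of $e^{t\cN}$ in the Grassmannian. By recurrence this limit is the initial fiber. Hence $\cD$ is constant along a dense trajectory.
\end{proof}

\begin{thm}[Stability of action-angle variables]\label{thm:Dirac}
Assume that $m\geq2$ and $r_0+l\geq2s+4$, and let $\Omega'$ be a compact subset of the interior of $\Omega$. For an open dense set of $(\varphi,h)$ the following holds.

Let $\cD$ be a regular Dirac structure of bi-corank $(r_0,s)$, and let $H_1,\hdots,H_l$ be Hamiltonian functions in involution for $\cD$. If $(\cD,H)$ is $C^\infty$-close to $(\cD_\varphi,h)$, then a neighborhood of $\bbT^{m+r_0}\times\Omega'$ is smoothly fibered by Lagrangian tori of $\cD$ on which the $H_i$ are constant. Near each of these tori, $\cD$ admits full action-angle variables \eqref{eqn:AA}.
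\end{thm}

In particular, the Casimir functions persist near each torus, although the characteristic foliation is allowed to vary. No cohomological condition is imposed on the perturbation.

\begin{proof}
Put $r=r_0+l$ and $p=m+r_0$. There are unique vector fields $X_1,\hdots,X_{r_0}$ in the kernel of $\cD$ with $d\vartheta_j(X_i)=\delta_{ij}$. There are also unique Hamiltonian vector fields $X_{r_0+i}$ of the $H_i$ with $d\vartheta_j(X_{r_0+i})=0$. All of them preserve $\cD$. Since $\cD$ is closed under the Courant bracket and the $H_i$ are in involution, each $[X_i,X_j]$ lies in the kernel. It is killed by all the $d\vartheta$'s, so it is zero.

The $X_i$ are $C^\infty$-close to
\[
\frac{\partial}{\partial\vartheta_j}-\nabla_x\varphi_j\cdot\frac{\partial}{\partial\theta},\qquad\nabla_xh_i\cdot\frac{\partial}{\partial\theta}.
\]
Choose $(-\varphi,h)$ in the open dense set of Proposition \ref{prop:Generic} ii). As in Corollary \ref{cor:Foliation}, this Liouville family is nondegenerate. By (R$'$) and compactness, there is also an $\ell$ such that its frequency maps and their $x$-derivatives of order at most $\ell$ span $\bbR^p$ at every point.

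By Theorem \ref{thm:Main}, after a change of coordinates close to the identity in $C^{\ell+1}$, we have $X_i=\omega_i(z)^\sharp$, and $\omega$ still has this spanning property. By Lemma \ref{lem:Preserve}, $\cD$ and the $H_i$ are $\bbT^p$-invariant. It remains to show that the torus action is Hamiltonian near each torus.

Let $\cS$ be the set of local sections of $\cD$ of the form $(\zeta(z)^\sharp,\gamma)$, where $\gamma$ is a $1$-form in the variables $z$. It is a module over the functions of $z$, and each $\omega_i$ occurs as a $\zeta$. If $(Y,\alpha)$ is an invariant section of $\cD$ and $(\zeta^\sharp,\gamma)\in\cS$, then their Courant bracket
\[
\Bigl((Y\zeta)^\sharp,\ \mathcal L_Y\gamma+\sum_j\zeta_j\,d\bigl(\alpha(e_j^\sharp)\bigr)\Bigr)
\]
again belongs to $\cS$. As $\cD$ is invariant and $C^\ell$-close to $\cD_\varphi$, it has invariant sections $(Y_i,\alpha_i)$ with $Y_i$ close to $\partial/\partial x_i$ in $C^\ell$. The iterated derivatives of the $\omega_j$ along the $Y_i$ span $\bbR^p$. So $\cS$ contains a section $(e_j^\sharp,\gamma_j)$ for every $j\leq p$.

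Thus the tori lie in the presymplectic leaves, and the characteristic foliation descends to a regular foliation in the variables $z$. Since $e_j^\sharp$ preserves the presymplectic forms, $\gamma_j$ is closed along the leaves. By the Poincar\'e lemma with parameters, $\gamma_j$ locally agrees along the leaves with the differential of a function $A_j(z)$. Hence $(e_j^\sharp,dA_j)\in\Gamma(\cD)$.

The $p$ vector fields $e_j^\sharp$ and the functions $z$ therefore form an integrable Hamiltonian system on a regular Dirac manifold. The theorem of \cite{Zung-Dirac} recalled above finishes the proof.
\end{proof}

\subsection{Final remarks}

For one vector field and $p\geq2$, condition (R) always fails, so our results agree with the classical picture. The ranges of dimensions in Proposition \ref{prop:Generic} are not claimed to be optimal. Counting the equations in \eqref{eqn:Linear} shows that (D) requires $2q\leq(r-1)p$. We proved that (D) is necessary only for affine frequency maps, and in other cases nonlinear obstructions may prevent drift even when (D) fails. Finally, the singular orbits treated here are those of a torus action. We do not know whether there is a similar theorem in the presence of hyperbolic or focus-focus singularities.

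\begin{thebibliography}{99}

\bibitem{AlishahLlave}
H.N. Alishah, R. de la Llave, {\it Tracing KAM tori in presymplectic dynamical systems}, J. Dynam. Differential Equations 24 (2012).

\bibitem{BN}
G. Binyamini, D. Novikov, {\it Multiplicity operators}, Israel J. Math. 210 (2015).

\bibitem{BroerSevryuk}
H.W. Broer, M.B. Sevryuk, {\it KAM theory: quasi-periodicity in dynamical systems}, Handbook of Dynamical Systems, Vol. 3 (2010), 249--344.

\bibitem{BE}
D.A. Buchsbaum, D. Eisenbud, {\it What makes a complex exact?}, J. Algebra 25 (1973), 259--268.

\bibitem{CDP}
Q. Chen, D. Damjanovi\'c, B. Petkovi\'c, {\it On simultaneous linearization of certain commuting nearly integrable diffeomorphisms of the cylinder}, Math. Z. 301 (2022).

\bibitem{DFS}
D. Damjanovi\'c, B. Fayad, M. Saprykina, {\it KAM-rigidity for parabolic affine abelian actions}, arXiv preprint (2023).

\bibitem{DK}
D. Damjanovi\'c, A. Katok, {\it Local rigidity of partially hyperbolic actions I. KAM method and $\bbZ^k$ actions on the torus}, Ann. of Math. 172 (2010), 1805--1858.

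\bibitem{Hamilton}
R.S. Hamilton, {\it The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. 7 (1982), 65--222.

\bibitem{Ito}
H. Ito, {\it Convergence of Birkhoff normal forms for integrable systems}, Comment. Math. Helv. 64 (1989), 412--461.

\bibitem{LangevinRosenberg}
R. Langevin, H. Rosenberg, {\it On stability of compact leaves and fibrations}, Topology 16 (1977), 107--111.

\bibitem{MarkusMeyer}
L. Markus, K.R. Meyer, {\it Generic Hamiltonian dynamical systems are neither integrable nor ergodic}, Mem. Amer. Math. Soc. 144 (1974).

\bibitem{Moser}
J. Moser, {\it On commuting circle mappings and simultaneous Diophantine approximations}, Math. Z. 205 (1990), 105--121.

\bibitem{Tougeron}
J.-C. Tougeron, Id\'eaux de fonctions diff\'erentiables, Springer, 1972.

\bibitem{Zung-Convergence}
N.T. Zung, {\it Convergence versus integrability in Poincar\'e--Dulac normal form}, Math. Res. Lett. 9 (2002), 217--228.

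\bibitem{Zung-Dirac}
N.T. Zung, {\it Action-angle variables on Dirac manifolds}, arXiv:1204.3865 (2012).

\bibitem{Zung-Conceptual}
N.T. Zung, {\it A conceptual approach to the problem of action-angle variables}, Arch. Ration. Mech. Anal. 229 (2018); arXiv:1706.08859.

\end{thebibliography}
\end{document}
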